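\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\OO}{\mathcal O}
\newcommand{\XX}{\mathcal X}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\csm}{csm}
\DeclareMathOperator{\Todd}{Todd}
\DeclareMathOperator{\spann}{span}
\DeclareMathOperator{\cone}{cone}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{introMain}{Theorem \ref{thm:main}}
\newtheorem*{introUniv}{Theorem \ref{thm:universal}}
\newtheorem*{introSharp}{Theorem \ref{thm:sharp}}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
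\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\begin{document}

\title[The cobordism ring of tropical manifolds]{The cobordism ring of tropical manifolds and a universal Noether formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that compact tropical manifolds, modulo modifications and semistable degenerations, form a ring isomorphic to the complex cobordism ring. The isomorphism is given by the Chern numbers of L\'opez de Medrano, Rinc\'on and Shaw, and it extends to manifolds with line bundles. Hence Chern numbers compute every invariant, with values in any abelian group, that respects these two operations. For the Euler characteristic this is Noether's Formula, in every dimension and with no face structure. Lastly, we show that double point degenerations do not suffice, in contrast with algebraic geometry, and that no fixed number of branches does.
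\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Chern classes of a tropical manifold were defined by L\'opez de Medrano, Rinc\'on and Shaw \cite{LRS}, who assembled them from the Chern--Schwartz--MacPherson (CSM) cycles of the matroids in its charts. They proved Noether's Formula
\begin{equation}\label{eq:noether}
\chi(X)=\frac{c_1^2+c_2}{12}
\end{equation}
for compact tropical surfaces that admit a Delzant face structure \cite[Theorem 6.3]{LRS}. They also conjectured that the topological Euler characteristic equals the Todd number in every dimension \cite[Conjecture 6.13]{LRS}.

Several related formulas are known. Shaw had obtained \eqref{eq:noether} for the surfaces that can be built from toric surfaces by tropical modifications and tropical sums \cite{ShawSurf}, and Cartwright gave a version for weak tropical surfaces \cite{Car}. For manifolds without boundary, Rau identified the top Chern number with the alternating sum of the tropical Hodge numbers \cite{RauPH}. For integral affine manifolds the conjecture follows from Klingler's theorem \cite{Kli}. Cheng proved Riemann--Roch formulas for the Chow rings of matroids \cite{Che}, and Tsutsui proposed extensions of the conjecture to divisors \cite{Tsu}.

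In this paper we prove a single theorem that accounts for all formulas of this kind, by lifting \eqref{eq:noether} to an identity between the manifolds themselves. Let $\Omega_n$ be the group generated by compact tropical $n$-manifolds under disjoint union, subject to two relations. The first identifies a manifold with its modifications. The second concerns a manifold $X$ that degenerates to a reduced normal crossing divisor $D_1+\dots+D_m$, and reads
\[
[X]=\sum_i[D_i]-\sum_{i<j}[P_{ij}]+\sum_{i<j<k}[P_{ijk}]-\cdots,
\]
where $P_I$ is an explicit $\PP^{|I|-1}$-bundle over $\bigcap_{i\in I}D_i$. For $m=2$ it describes Shaw's tropical sum, and it is the analogue of the double point relation of Levine and Pandharipande \cite{LP}. The same relations for manifolds with $k$ line bundles define a group $\Omega_n(k)$. The precise definitions are in Section \ref{sec:ring}.

\begin{introMain}
There is a ring isomorphism $\Omega_*\cong MU_{2*}$ that preserves Chern numbers. More generally, for every $k$ there is an isomorphism
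\[
\Omega_*(k)\cong MU_{2*}\big((\CP^\infty)^k\big)
\]
that preserves characteristic numbers.
\end{introMain}

The theorem holds over $\Z$. The manifolds need not be projective or carry a face structure, their boundary may cross itself, and their matroids need not be realisable. It is a tropical counterpart of the theorems of Levine--Pandharipande and Lee--Pandharipande \cite{LP,LeeP}. Their proofs use Bertini's theorem and resolution of singularities, and ours uses neither.

Call an invariant of compact tropical manifolds \textbf{additive} if it respects the relations of $\Omega_n$. In Section \ref{sec:noether} we deduce that every additive invariant has a Noether formula.

\begin{introUniv}[Universal Noether's Formula]
The additive invariants of compact tropical $n$-manifolds with values in an abelian group $A$ are exactly the homomorphisms $MU_{2n}\to A$, evaluated on the class with the same Chern numbers. For $n=2$, every additive invariant $\phi$ satisfies
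\[
\phi(X)=\frac{c_1^2+c_2}{12}\,\phi(\PP^1\times\PP^1)+\frac{c_1^2-2c_2}{3}\,\big(\phi(\PP^2)-\phi(\PP^1\times\PP^1)\big),
\]
and both coefficients are integers.
\end{introUniv}

The Euler characteristic is additive. This one case gives \eqref{eq:noether} for all compact tropical surfaces, and also \cite[Conjecture 6.13]{LRS}. We further obtain all the congruences satisfied by tropical Chern numbers, and we show that $\chi$ is, up to a factor, the only topological invariant that Chern numbers compute linearly.

In Section \ref{sec:sharp} we ask whether modifications and sums alone would be enough. This would be the literal analogue of \cite{LP}, and it is false.

\begin{introSharp}
For every $m\geq2$ there is, in some dimension, an integer-valued invariant that respects disjoint unions, modifications, and all degenerations with at most $m$ branches through each point, but is non-zero on a manifold whose Chern numbers all vanish.
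\end{introSharp}

The strategy of checking an identity on generators of a cobordism ring is Hirzebruch's \cite{Hir}. In Section \ref{sec:toric} we show that toric manifolds generate $\Omega_*$. For this we give an intrinsic version of the degenerations used for embedded tropical varieties in \cite{HK,IKMZ}, followed by an induction on blowups and modifications in the spirit of \cite{ShawInt,AP}. In Section \ref{sec:MU} we show that $\Omega_*$ needs only one generator in each degree, by extracting a symmetric cocycle from projective bundles and applying Lazard's lemma. The idea of describing a formal group law by projective bundles comes from \cite{LP}; see also \cite{AY}. That toric varieties generate $MU_*$ was shown in \cite{SU}, and our argument recovers this fact.

\section{Preliminaries}

\subsection{Tropical manifolds}

Let $\T=[-\infty,\infty)$, and let $M$ be a loopless matroid on a set $E$. For $v\in\R^E$, the bases of minimal $v$-weight form a matroid $M_v$. The Bergman fan $B(M)\subset\R^E/\R\mathbf 1$ is the set of $v$ for which $M_v$ is loopless, and its star at $v$ is $B(M_v)$. A \textbf{matroidal fan} is a set identified with some $B(M)$ by an invertible integer linear map. Products of matroidal fans are matroidal, by parallel connection \cite[Proposition 3.7]{LRS}. If $M$ has connected components $M_0,\dots,M_c$, then
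\begin{equation}\label{eq:components}
B(M)\cong B(M_0)\times\dots\times B(M_c)\times\R^c,
\end{equation}
and $\R^c$ is the lineality space \cite[Section 2]{FR}. So the quotient of a matroidal fan by a rational subspace of its lineality space is matroidal.

Tropical manifolds are as in \cite[Definition 2.3]{LRS}, except that a non-compact one may have an infinite atlas. Every point has a \textbf{centred chart}. This is a chart with coordinates $(t,v)\in\T^r\times B$, with $B$ matroidal, in which the point is $(-\infty,\dots,-\infty,0)$. A change of centred chart acts linearly on $v$, permutes the $t_i$, and adds integer affine functions of $v$ to them. We write $\partial X$ for the boundary, where some $t_i$ is $-\infty$, and $X^\circ$ for its complement.

A \textbf{line bundle} is given by integer affine transition functions. A \textbf{boundary divisor} is a closed set $D$, possibly disconnected, that has a single equation $t_i=-\infty$ in a chart centred at any of its points. The local functions $t_i$ define a line bundle $\OO(D)$. If $\partial X$ crosses itself, it is not a union of boundary divisors in this sense. A \textbf{stratum} is a transverse intersection of boundary divisors.

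A \textbf{toric manifold} is the tropical toric variety $\T\Sigma$ of a complete unimodular fan, and $\PP^n$ denotes tropical projective space. Toric constructions are given by monomial formulas, so they make sense over any tropical manifold. We need two of them. Line bundles $L_1,\dots,L_k$ on $Y$ define a projective bundle $\PP(L_1\oplus\dots\oplus L_k)\to Y$. It has boundary divisors $E_1,\dots,E_k$ with $\OO(E_i)=\OO(1)\otimes L_i$. A stratum $Z\subset X$ has a split normal bundle $N_Z$ and a blowup $\Bl_ZX$. The exceptional divisor is $\PP(N_Z)$, with normal bundle $\OO(-1)$.

\subsection{Intersection numbers}

All piecewise affine functions have integer slopes. Such a function is \textbf{tame} if it is real valued and, near the centre of every centred chart, independent of $t$. A tropical cycle is \textbf{tame} if it is locally of the form $\T^r\times A$. The divisor $g\cdot Z$ of a tame function on a tame cycle \cite{AR} is tame. A \textbf{cocycle} is an operator on tame cycles that is given locally by a polynomial in tame functions. Cocycles commute with each other and with the restriction $Z\mapsto Z|_D$ to a boundary divisor.

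We note that the cocycle $(1+f)(1+g)$ does not change when $f,g$ are replaced by $\max(f,g)$ and $h=\min(f,g)$. Indeed, the difference is $(f-h)(g-h)$. Locally there is a simplicial fan on each cone of which one of these two factors vanishes, and such a product acts as zero.

\begin{lemma}\label{lem:section}
Over a relatively compact open set, every line bundle has a tame section.
\end{lemma}

\begin{proof}
Take finitely many trivialisations $s_a$, defined near the closures of relatively compact open sets $U_a$. Choose tame functions $b_a\geq0$ that equal $1$ outside a compact subset of $U_a$ and whose zero sets cover the given set. Put $s(x)=\max\{s_a(x)-Kb_a(x):x\in U_a\}$. The differences $s_a-s_{a'}$ are bounded. So for a large integer $K$, the term of index $a$ never attains the maximum near the frontier of $U_a$, and $s$ is tame.
\end{proof}

The local equations of a tame section of $L$ define a cocycle $c_1(L)$. We say that a function $d$ has a \textbf{pole along} a boundary divisor $D$ if $d$ is tame off $D$ and $d+t_i$ is tame near each point of $D$. Such a function is a tame section of $\OO(D)$, and we let it act as $c_1(\OO(D))$. If $d$ has compact support and $Z$ is a tame $1$-cycle, then
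\begin{equation}\label{eq:residue}
\deg(d\cdot Z)=\deg(Z|_D).
\end{equation}
To see this, add up the weighted outgoing slopes of $d$ at all vertices of $Z$. Only the legs that end on $D$ contribute. Taking $D=\emptyset$, we see that degrees on a compact manifold do not depend on the choice of tame sections.

\subsection{Chern numbers}

For $v\in\R^E$, let $f_1(v)\leq\dots\leq f_c(v)$ be the coordinates $v_e$ with $e$ outside a basis of $M_v$. After subtracting one fixed coordinate, these are piecewise linear functions on $\R^E/\R\mathbf 1$. By \cite[Section 2.3]{RauLH}, and also \cite{BEST},
\[
\csm(B(M))=\prod_j(1+f_j)^{-1}\cdot B(M).
\]
The intersection product in a matroidal fan $B$ satisfies $(g\cdot A)\cdot Z=g\cdot(A\cdot Z)$ and $B\cdot Z=Z$ \cite[Theorem 4.5]{FR}. Therefore intersection with the total CSM cycle of $X^\circ$ is a cocycle $\bar c(X)$, given in each chart by $\prod_j(1+f_j)^{-1}$.

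Now let $X$ be compact. Let $\tilde D$ be the tropical manifold whose points are the pairs consisting of a point of $\partial X$ and a local branch of $\partial X$ through it, and let $N$ be its normal bundle. By the form of the coordinate changes, a neighbourhood $U$ of $\tilde D$ in the total space of $N$ has a local isomorphism $\nu\colon U\to X$. Let $s$ be a tame section of $N$ and let $t$ be the fibre coordinate. For $R\gg0$, the function
\[
d=\max(s-R-t,0)
\]
has compact support in $U$ and a pole along $\tilde D$. We call it a \textbf{collar}.

More generally, a \textbf{boundary function} is a compactly supported function $d$ with a pole along $\tilde D$, defined on any manifold $U\supset\tilde D$ with a local isomorphism $\nu\colon U\to X$ that extends $\tilde D\to X$. Its \textbf{sheets} at $x$ are its finitely many non-zero germs at the points of $\nu^{-1}(x)$. A sum or product over the sheets is a cocycle on $X$.

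\begin{defi}
The \textbf{Chern cocycle} of $X$ is $c(X)=\bar c(X)\prod(1+d)$, where the product is over the sheets of a boundary function. The \textbf{characteristic numbers} of $(X;L_1,\dots,L_k)$ are the degrees $\int_X\gamma=\deg(\gamma\cdot X)$, where $\gamma$ is a polynomial in the $c_i(X)$ and the $c_1(L_j)$. For $k=0$ they are the \textbf{Chern numbers}.
\end{defi}

These numbers do not depend on $d$. Indeed, for a tame $j$-cycle $Z$, Equation \eqref{eq:residue} on $U$ gives $\deg(\sum d^j\cdot Z)=\deg(c_1(N)^{j-1}\cdot Z|_{\tilde D})$. So in a product of power sums we may change $d$ in one factor at a time.

They are also the numbers considered in \cite{LRS}. For a collar, a product of distinct sheets cuts out a copy of the corresponding boundary stratum that has been moved into $X^\circ$, and this copy returns to the stratum as $R\to\infty$. Thus $c_i(X)\cdot X$ is the cycle $\csm_{n-i}(X)$ with its boundary components replaced by rationally equivalent cycles of sedentarity $0$. This is how products are formed in \cite[Section 2.4]{LRS}.

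\begin{exa}[\emph{Toric manifolds}]\label{ex:toric}
On a toric manifold, $\bar c=1$ and we may take $c=\prod_\rho(1+c_1(\OO(D_\rho)))$. By \eqref{eq:residue}, products of distinct boundary divisors have their classical degrees, and the classical linear relations hold. So a toric manifold with toric line bundles has the same characteristic numbers as the complex toric variety with the same fan.
\end{exa}

\begin{exa}[\emph{Projective bundles}]\label{ex:bundle}
Let $P=\PP(L_1\oplus\dots\oplus L_k)\to Y$, and put $y_i=c_1(L_i)$ and $\xi=c_1(\OO(1))$. The cocycle $\bar c(P)$ is pulled back from $Y$, so $c(P)=c(Y)\prod_i(1+\xi+y_i)$ inside any degree. For a polynomial $h$ whose coefficients are characteristic cocycles of $Y$,
\begin{equation}\label{eq:fibre}
\int_Ph(\xi)=\int_Y\sum_i\frac{h(-y_i)}{\prod_{j\neq i}(y_j-y_i)}.
\end{equation}
Both sides vanish on multiples of $\prod_i(\xi+y_i)$, because $\bigcap E_i=\emptyset$. Both vanish when $\deg h<k-1$, for dimension reasons. They agree on multiples of $\prod_{j\neq1}(\xi+y_j)$, which cuts out a section. This proves \eqref{eq:fibre}.
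\end{exa}

\section{The cobordism ring}\label{sec:ring}

\subsection{Modifications and degenerations}

Let $e$ be an element of $M$ that is not a coloop, and normalise some other coordinate to be $0$. A minimal basis of $M$ is obtained from a minimal basis of $M\setminus e$ by adding $e$ and deleting a heaviest element of the resulting circuit. Let $g(v)$ be the largest coordinate on this circuit other than $v_e$. Then $B(M)$ is the union of the graph $v_e=g$ over $B(M\setminus e)$ and the half-lines $v_e\leq g$ over $B(M/e)$ \cite{ShawInt}. Here $B(M/e)$ is empty if $M/e$ has a loop. Let $\overline{B(M)}$ be obtained by adding the endpoints $v_e=-\infty$.

\begin{defi}
A \textbf{modification} is a map $\tilde X\to X$ of compact tropical manifolds which, over a neighbourhood of each point of $X$, is isomorphic to the restriction over an open set of a projection $\T^r\times\overline{B(M)}\to\T^r\times B(M\setminus e)$.
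\end{defi}

\begin{defi}
A \textbf{degeneration} is a tropical manifold $\XX$ with a proper map $\theta\colon\XX\to[-\infty,a)$ and boundary divisors $D_1,\dots,D_m$ whose union is $\theta^{-1}(-\infty)$, such that:
\begin{enumerate}
\item near a point where $\theta$ is finite, $\theta$ is the last coordinate in a chart $\T^r\times B\times\R$;
\item near a point where $\theta=-\infty$, there is a centred chart in which the $D_i$ through the point are defined by distinct coordinates $t_j$, and $\theta$ is the sum of these coordinates.
\end{enumerate}
For $s\in\R$ with $s<a$, the fibre $X_s=\theta^{-1}(s)$ is a compact tropical manifold. For $\emptyset\neq I\subset\{1,\dots,m\}$ we put
\[
D_I=\bigcap_{i\in I}D_i,\qquad P_I=\PP\Big(\bigoplus_{i\in I}\OO(D_1+\dots+D_i)|_{D_I}\Big).
\]
\end{defi}

\begin{defi}
The group $\Omega_n(k)$ is generated by the isomorphism classes of compact tropical $n$-manifolds with $k$ line bundles. Disjoint union is identified with addition, and we impose the relations
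\begin{align}
[\tilde X]&=[X]&&\text{for each modification,}\tag{M}\label{eq:M}\\
[X_s]&=\sum_{I\neq\emptyset}(-1)^{|I|-1}[P_I]&&\text{for each degeneration and each }s.\tag{D}\label{eq:D}
\end{align}
In \eqref{eq:M} the line bundles are pulled back from $X$, and in \eqref{eq:D} they are pulled back from $\XX$. We write $\Omega_n=\Omega_n(0)$.
\end{defi}

\begin{exa}[\emph{Blowups}]\label{ex:blowup}
Let $Z\subset X$ be a stratum. The blowup of $X\times\T$ along $Z\times\{-\infty\}$ is a degeneration of $X$. It has two components, $\PP(N_Z\oplus\OO)$ and $\Bl_ZX$, which meet along $\PP(N_Z)$. Hence
\begin{equation}\label{eq:blowup}
[\Bl_ZX]-[X]=[\PP(\OO_{\PP(N_Z)}(-1)\oplus\OO)]-[\PP(N_Z\oplus\OO)],
\end{equation}
with any line bundles pulled back from $X$.
\end{exa}

\begin{rem}\label{rem:operations}
The product of a degeneration with a compact tropical manifold is a degeneration. The same is true of modifications, by a parallel connection at an element other than $e$. So $\Omega_*$ is a graded ring, and there are products $\Omega_*(k)\times\Omega_*(k')\to\Omega_*(k+k')$. Likewise, a projective bundle over a modification or a degeneration is again one. Forming the projective bundle of some of the line bundles, and keeping any tensor products of $\OO(1)$ and the given bundles, is therefore an $\Omega_*$-linear operation between the groups $\Omega_*(k)$.
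\end{rem}

\subsection{Invariance of Chern numbers}

\begin{prop}\label{prop:invariance}
Characteristic numbers respect \eqref{eq:M} and \eqref{eq:D}.
\end{prop}

\begin{proof}
Consider a modification. The functions $f_j$ of $M$ are, up to pointwise reordering, those of $M\setminus e$ together with $f=\max(g,v_e)$. The function $d_0=f-v_e$ is the distance to the top of the fibre. So it is defined on all of $\tilde X$, and it has a pole along the new boundary divisor. Use $d_0$ and the pullback of a boundary function of $X$ as a boundary function of $\tilde X$. The factors $(1+f)^{-1}$ and $1+d_0$ then cancel, and in every chart $c(\tilde X)$ is the pullback of $c(X)$. The projection formula \cite{AR} gives \eqref{eq:M}.

Now consider a degeneration. Fix $s$, and shrink $\XX$ to $\theta^{-1}[-\infty,s')$ with $s<s'<a$. Choose functions $x_i$ with a pole along $D_i$ and support in $\{\theta<s\}$. Choose also a collar $d$ for the remaining branches of $\partial\XX$; its support is proper over $\XX$. Let $\Phi(x)=1+a_1x+a_2x^2+\cdots$ have indeterminate coefficients. Let $\gamma$ be the multiplicative sequence of $\Phi$, evaluated on $\bar c(\XX)\prod(1+d)$, times a monomial in the $c_1(L_j)$. The coefficients of the numbers $\int_{X_s}\gamma$ span the characteristic numbers of $X_s$.

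Put $y_i=x_1+\dots+x_i$. The function $y_m-\max(s-\theta,0)$ is tame with compact support, and $\max(s-\theta,0)$ cuts out $X_s$. Since the $x_i$ vanish near $X_s$, Equation \eqref{eq:residue} gives
\begin{equation}\label{eq:generalfibre}
\deg\big(\gamma\,y_m\,G(x_1,\dots,x_m)\cdot\XX\big)=G(0)\int_{X_s}\gamma
\end{equation}
for every power series $G$.

The Chern cocycle of $D_I$ is the restriction of $\bar c(\XX)\prod(1+d)\prod_{j\notin I}(1+x_j)$. By \eqref{eq:residue} and \eqref{eq:fibre}, the corresponding characteristic number of the right-hand side of \eqref{eq:D} is $\deg(\gamma H\cdot\XX)$, where $H$ is the power series
\begin{align*}
H&=\sum_{I\neq\emptyset}(-1)^{|I|-1}\prod_{j\in I}x_j\prod_{j\notin I}\Phi(x_j)\sum_{i\in I}\prod_{j\in I\setminus i}\frac{\Phi(y_j-y_i)}{y_j-y_i}\\
&=\sum_{i=1}^mx_i\prod_{j\neq i}\Big(\Phi(x_j)-x_j\frac{\Phi(y_j-y_i)}{y_j-y_i}\Big).
\end{align*}
For $i<m$ the factor $j=i+1$ is zero. For $i=m>1$ the factor $j=1$ vanishes when $y_m=0$. So $y_m$ divides $H$. The first expression shows that $H$ has lowest term $y_m$. Hence $H=y_mG$ with $G(0)=1$, and \eqref{eq:generalfibre} gives \eqref{eq:D}.
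\end{proof}

\section{Reduction to toric manifolds}\label{sec:toric}

Let $\Sigma$ be a unimodular fan whose support is matroidal. The closure $X_\Sigma$ of $|\Sigma|$ in $\T\Sigma$ is a compact tropical manifold, and we call it \textbf{linear}. The strata of a linear manifold are linear, and so are its blowups along strata.

\subsection{Existence of degenerations}

We use the following theorem of Knudsen, Mumford and Waterman \cite[Chapter III]{KKMS}. For a finite complex of lattice polytopes, glued along faces by lattice isomorphisms, some positive integer dilate has a triangulation into unimodular lattice simplices.

\begin{prop}\label{prop:degeneration}
Every compact tropical manifold $X$ is the fibre $X_0$ of a degeneration whose non-empty strata $D_I$ are linear. Finitely many given line bundles on $X$ can be required to extend to $\XX$.
\end{prop}

\begin{proof}
\emph{Step 1: a cell decomposition.} Choose tame sections of the line bundles and a collar $d$. If $R$ is large, the image of the support of $d$ is covered by centred charts in which the sections do not depend on $t$ and the sheets of $d$ are $\max(s_i(v)-R-t_i,0)$. Let $C\subset X^\circ$ be the compact set where all sheets vanish. Then $X^\circ$ is the union of the orthants $x+\R^J_{\leq0}$, where $x\in C$ and $t_i=s_i-R$ at $x$ for all $i\in J$.

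Finitely many bump functions and cut-off chart coordinates give a piecewise affine injection $u\colon C\to\R^N$. Write $C$ as a finite union of small polytopes with rational slopes, each in a chart, on which $u$, the $s_i$ and the sections are affine. Cut $\R^N$ by rational hyperplanes, so that the image of each polytope is a union of cells, and pull these cells back to $C$. Each set $\{t_i=s_i-R\}$ meets a cell in a face or not at all. Adding the orthants, we obtain a finite polyhedral decomposition of $X^\circ$ with cells
\[
\rho=\sigma+\R^J_{\leq0}\cong\sigma\times\R^J_{\leq0},
\]
where $\sigma$ is a cell of $C$. If the polytopes were small enough, all cells containing a given vertex lie in one chart.

\emph{Step 2: an integral model.} The lattice lengths $\ell$ of the bounded edges satisfy the equations which say that every bounded $2$-cell closes up. These are homogeneous linear equations with integer coefficients, so they have a positive integer solution $\ell'$. Any positive solution determines, for each bounded cell $\sigma$, a polytope with the same normal fan as $\sigma$ and the given edge lengths. Indeed, the equations allow us to place the vertices, and the resulting support function is strictly convex across every wall. For $\ell'$ we get lattice polytopes $\sigma'$, glued in the same way as the $\sigma$. After replacing $\ell'$ by a multiple, this complex has a unimodular triangulation $\mathcal T$.

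\emph{Step 3: the total space.} Choose $a>0$ with $\ell-a\ell'>0$. For a cell $\rho$ and $\theta<a$, let $\rho_\theta$ be the polyhedron with the same normal fan as $\rho$ and with edge lengths $\ell-\theta\ell'$, placed with a chosen vertex at the origin. Put
\[
\tilde\rho=\{(x,\theta):\theta<a,\ x\in\rho_\theta\}.
\]
This is the part $\theta<a$ of a polyhedron, and its faces correspond to those of $\rho$. Another choice of vertex changes it by an integer affine map that preserves $\theta$. Its recession cone is $\cone(\sigma'\times\{-1\})\times\R^J_{\leq0}$, and $\mathcal T$ subdivides this cone into a unimodular fan. Take the closure of $\tilde\rho$, over $\theta<a$, in the tropical toric variety of that fan, and glue the closures along faces. We obtain a Hausdorff space $\XX$ with a proper map $\theta$ to $[-\infty,a)$ whose fibre over $0$ is $X$.

Let $z\in\XX$. Let $\rho$ be the smallest cell such that $z$ lies in the closure of $\tilde\rho$, and let $\kappa$ be the cone that indexes the toric orbit of $z$. Using the chart of $X$ at a vertex of $\rho$, place all the $\tilde\rho_1$ with $\rho_1\supset\rho$ in one vector space. Their tangent cones along $\tilde\rho$ have union $B\times\R$, where $B$ is the star of $X$ along $\rho$. The point $z$ lies in the relative interior of $\tilde\rho$ or is the end of a ray in it. So a facet inequality of $\tilde\rho_1$ is either an equality on $\tilde\rho$ or strict near $z$. Hence, near $z$, the space $\XX$ is the closure of $B\times\R$ in the affine toric variety of $\kappa$. Since $\kappa$ is unimodular and lies in the lineality space, this closure is
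\[
\T^{\dim\kappa}\times\big((B\times\R)/\spann\kappa\big).
\]
These charts make $\XX$ a tropical manifold. The primitive generators of $\kappa$ have $\theta=0$ or $\theta=-1$, and the latter are indexed by vertices of $\mathcal T$. So $\theta$ is a degeneration, with one divisor $D_i$ for each vertex of $\mathcal T$.

The stratum $D_I$ is empty unless $I$ is the vertex set of a simplex of $\mathcal T$. In that case let $\kappa$ be the cone over the simplex, and let $\sigma'$ be the smallest cell that contains the simplex. For $\rho_1\supset\sigma$, the set $\tilde\rho_1+\spann\kappa$ is the tangent cone of $\tilde\rho_1$ along $\tilde\sigma$, because all other facet inequalities increase strictly along the relative interior of $\kappa$. Therefore $D_I=X_\Sigma$, where $\Sigma$ is the fan of the cones containing $\kappa$, taken modulo $\spann\kappa$. Its support is the matroidal fan $(B\times\R)/\spann\kappa$, with $B$ the star of $X$ along $\sigma$.

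Finally, along a cell $\rho$, a local equation of one of the chosen sections is an integer affine function plus a piecewise linear function on $B/\spann\rho$. Regard the latter as a function on the above chart of $\XX$. These functions are tame, and on overlaps they differ by integer affine functions. They define the required extension of the line bundle.
\end{proof}

\subsection{Linear manifolds}

For $\alpha\in\Z_{\geq0}^k$, let $\beta_\alpha\in\Omega_{|\alpha|}(k)$ be the class of $\PP^{\alpha_1}\times\dots\times\PP^{\alpha_k}$ with its $k$ bundles $\OO(1)$. Call a class \textbf{standard} if it is an integer combination of products $[T]\beta_\alpha$ with $T$ toric.

We use the weak factorisation theorem for fans \cite{Mor,Wlo}. It says that two unimodular fans with the same support are joined by a sequence of unimodular stellar subdivisions and their inverses.

\begin{prop}\label{prop:generation}
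Every class in $\Omega_*(k)$ is standard.
\end{prop}

\begin{proof}
A projective bundle over $\beta_\alpha$ is toric. So Remark \ref{rem:operations} gives:
\begin{itemize}
\item[$(*)$] if $[Y;V_1,\dots,V_j,L_1,\dots,L_k]$ is standard, so is $[\PP(V_1\oplus\dots\oplus V_j);L_1,\dots,L_k]$.
\end{itemize}
By $(*)$ and Proposition \ref{prop:degeneration}, it is enough to treat $[X;L_1,\dots,L_k]$ with $X=X_\Sigma$ linear. We argue by induction on $n=\dim X$, for all $k$ at once. The case $n=0$ is clear. Write $\equiv$ for congruence modulo standard classes.

\emph{Blowups.} The right-hand side of \eqref{eq:blowup} consists of projective bundles over linear manifolds of smaller dimension. By induction and $(*)$, blowing up a stratum of a linear manifold of dimension at most $n$, and pulling back its line bundles, does not change its class modulo standard classes.

\emph{Line bundles.} Let $D$ be the boundary divisor of a ray of $\Sigma$. We claim that
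\begin{equation}\label{eq:twist}
[X;L_1(D),L_2,\dots]\equiv[X;L_1,L_2,\dots].
\end{equation}
Take the degeneration of Example \ref{ex:blowup} with $Z=D$. Its components are $X$ and $P=\PP(N_D\oplus\OO)$. The strict transform of $D\times\T$ misses the component $X$ and meets $P$ in a section $S$. Apply \eqref{eq:D} with and without twisting $L_1$ by this strict transform. The difference of the two sides of \eqref{eq:twist} becomes
\[
[P;L_1(S),L_2,\dots]-[P;L_1,L_2,\dots].
\]
The second term is standard by $(*)$. The first has the form $[\PP(V_1^{-1}\oplus V_2^{-1});\OO(1),L_2,\dots]$ for suitable line bundles $V_1,V_2$ on $D$. By induction applied to $[D;V_1,V_2,L_2,\dots]$, and by Remark \ref{rem:operations}, it suffices to show that
\[
[\PP(\OO(-1,0)\oplus\OO(0,-1));\OO(1)]\quad\text{over }\PP^i\times\PP^j
\]
is standard when $i+j<n$. This is the blowup of $\PP^{i+j+1}$ along two complementary coordinate subspaces, with the pullback of $\OO(1)$. It is therefore congruent to $\beta_{i+j+1}$, and \eqref{eq:twist} follows.

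Every line bundle on $X$ is trivial on the fan $X^\circ$, since a trivialisation near the origin extends along rays. Near a boundary point this trivialisation is an affine function of $v$ plus an integer combination of the $t_i$, and the coefficient of $t_i$ is constant along its divisor. So the bundle is $\OO(\sum a_\rho D_\rho)$. By \eqref{eq:twist} we may now assume that all $L_j$ are trivial.

\emph{Matroids.} By weak factorisation, the class of $X_\Sigma$ modulo standard classes depends only on the support $B(M)$. We use induction on the size of the ground set. If all elements are coloops, then $X_\Sigma$ is toric. Otherwise, let $e$ not be a coloop. Let $\Sigma'$ be the fan of flags of flats of $M\setminus e$. The function $g$ is linear on its cones, and $B(M/e)$ is the support of a subfan. The graphs of $g$ over these cones, together with the downward cones over $B(M/e)$, form a unimodular fan $\Sigma$ on $B(M)$.

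We check that $X_\Sigma\to X_{\Sigma'}$ is a modification. Let $\sigma$ be the graph over $\sigma'\in\Sigma'$, and let $v$ lie in its relative interior. Then $e$ is not a coloop of $M_v$. Near the orbit of $\sigma'$, the map is the product of $\T^{\dim\sigma}$ with $\overline{B(M_v)}\to B(M_v\setminus e)$, taken modulo $\spann\sigma$. By \eqref{eq:components}, this is the projection for the component of $M_v$ that contains $e$, multiplied by $\T^{\dim\sigma}$ and a matroidal fan. So \eqref{eq:M} gives $[X_\Sigma]=[X_{\Sigma'}]$, which is standard by induction.
\end{proof}

\section{Comparison with complex cobordism}\label{sec:MU}

We recall the theorem of Milnor and Novikov \cite{Sto}. The ring $MU_*$ is a polynomial ring over $\Z$ with one generator in each degree $2n>0$, and its elements are determined by their Chern numbers. Let $s_n$ be the Chern number given by the $n$-th power sum of the Chern roots. Let $\epsilon_n=p$ if $n+1$ is a power of a prime $p$, and $\epsilon_n=1$ otherwise. Then $s_n$ vanishes on decomposable classes, and any classes with $s_n=\pm\epsilon_n$ form a system of polynomial generators. The module $MU_*((\CP^\infty)^k)$ is free on the complex analogues of the $\beta_\alpha$, and its elements are determined by their characteristic numbers.

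By Propositions \ref{prop:invariance} and \ref{prop:generation} and Example \ref{ex:toric}, there is a unique homomorphism
\begin{equation}\label{eq:comparison}
\Omega_*(k)\longrightarrow MU_{2*}\big((\CP^\infty)^k\big)
\end{equation}
that preserves characteristic numbers. It sends a toric manifold to the complex toric variety with the same fan, so it respects products.

\subsection{Indecomposable classes}

Fix $n\geq1$, and let $Q$ be the quotient of $\Omega_n$ by the span of all products of two classes of positive dimension. In this subsection all classes of dimension $n$ are taken in $Q$.

By Proposition \ref{prop:generation}, a class $[Y;L_1,\dots,L_k]$ equals $\sum r_\alpha\beta_\alpha$ with $r_\alpha\in\Omega_*$. Comparing characteristic numbers gives $r_\alpha=\int_Y\prod_jc_1(L_j)^{\alpha_j}$ when $|\alpha|=\dim Y$. An operation from Remark \ref{rem:operations} that raises the dimension sends all the other terms to decomposable classes. So there are unique homogeneous polynomials $p\in Q[x]$ of degree $n-1$ and $b\in Q[x,y]$ of degree $n-2$ such that
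\begin{align*}
[\PP(L\oplus\OO)]&=\int_Yp(c_1(L))&&(\dim Y=n-1),\\
[\PP(\OO_{\PP(L\oplus L')}(-1)\oplus\OO)]-[\PP(L\oplus L'\oplus\OO)]&=\int_Yb(c_1(L),c_1(L'))&&(\dim Y=n-2).
\end{align*}
Here $b=0$ if $n=1$. Uniqueness gives $p(-x)=p(x)$ and $b(x,y)=b(y,x)$. By \eqref{eq:blowup}, blowing up a stratum $Z$ of codimension two, with normal bundle $L\oplus L'$, adds $\int_Zb(c_1(L),c_1(L'))$ to the class.

Now let $Z$ be a stratum of codimension $r\geq3$ in a toric manifold $X$, and let $C\supset Z$ be a stratum of codimension $r-1$. The two stellar subdivisions can be made in either order, so
\begin{equation}\label{eq:order}
\Bl_{\tilde C}\Bl_ZX=\Bl_{Z'}\Bl_CX.
\end{equation}
Here $\tilde C\cong C$ is the strict transform of $C$, and $Z'=\PP(N_C|_Z)$ is the preimage of $Z$, which has codimension two.

\begin{lemma}\label{lem:coefficients}
The coefficients of $p$ and $b$ generate $Q$.
\end{lemma}

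\begin{proof}
Toric manifolds generate $Q$. For $n=1$ the only one is $\PP^1$, whose class is $p$. Let $n\geq2$. By \eqref{eq:order} and induction on the codimension, every toric blowup changes the class by a combination of coefficients of $b$. By weak factorisation, every toric manifold is joined by blowups and blowdowns to $(\PP^1)^n$, which is zero in $Q$.
\end{proof}

A primitive integer linear form is a coordinate in some basis, so multiplication by it is injective on $Q$-valued polynomials. The divided differences below are therefore well defined.

\begin{lemma}\label{lem:identities}
We have
\begin{equation}\label{eq:elementary}
z\,b(x,z)+p(x)=z\,b(z-x,z)+p(z-x).
\end{equation}
Moreover, the following polynomial is symmetric in $u,v,w$:
\[
b_3(u,v,w)=\frac{b(u,v)-b(u-w,v-w)}{w}+\frac{b(u,w)-b(v,w)}{v-u}.
\]
\end{lemma}

\begin{proof}
For $n=1$, Equation \eqref{eq:elementary} is trivial. Let $n\geq2$. Let $D$ be a boundary divisor, of class $z$, in a toric manifold $Y$ of dimension $n-1$. Let $L$ be a line bundle on $Y$ of class $x$. We use the elementary transformation along $D$. The blowup of $\PP(L\oplus\OO)$ along the zero section over $D$ equals the blowup of $\PP(L(-D)\oplus\OO)$ along the infinity section over $D$. The two centres have normal classes $(x,z)$ and $(z-x,z)$. Hence
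\[
\int_D\big(b(x,z)-b(z-x,z)\big)=\int_Y\big(p(x-z)-p(x)\big)=\int_D\frac{p(x-z)-p(x)}{z}.
\]
Every $\beta_\alpha\in\Omega_{n-2}(2)$ occurs as $(D;L,N_D)$, since we may take $Y=\PP(N_D\oplus\OO)$. So the two integrands over $D$ are equal as polynomials, which is \eqref{eq:elementary}.

For $n\leq2$ we have $b_3=0$. Let $n\geq3$. Let $Z$ be the intersection of three boundary divisors of a toric manifold $X$, with classes $u,v,w$, and let $C$ be the intersection of the first two. In \eqref{eq:order}, the centre $\tilde C$ has normal classes $(u-w,v-w)$, and $Z'$ has normal classes $(-\xi,w)$. Using \eqref{eq:fibre}, we get
\[
[\Bl_ZX]-[X]=\int_C\big(b(u,v)-b(u-w,v-w)\big)+\int_{Z'}b(-\xi,w)=\int_Zb_3(u,v,w).
\]
The left-hand side does not depend on the order of the three divisors. Every $\beta_\alpha\in\Omega_{n-3}(3)$ occurs as $Z$ with its normal bundles, in $X=\PP(N_Z\oplus\OO)$. So $b_3$ is symmetric.
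\end{proof}

\begin{lemma}\label{lem:cocycle}
The polynomial $F(x,y)=xy\big((x+y)\,b(x,x+y)-p(y)\big)$ is symmetric and satisfies
\begin{equation}\label{eq:cocycle}
F(x,y)+F(x+y,z)-F(x,y+z)-F(y,z)=0.
\end{equation}
\end{lemma}

\begin{proof}
Symmetry is \eqref{eq:elementary} with $z=x+y$. Put $v=x+y$ and $w=x+y+z$. The terms of \eqref{eq:cocycle} that involve $p$ add up to $-x\Delta$, where
\[
\Delta=y\,p(y)+z\,p(z)-(y+z)\,p(y+z).
\]
The terms that involve $b$ are
\[
xyv\,b(x,v)+vzw\,b(v,w)-x(y+z)w\,b(x,w)-yz(y+z)\,b(y,y+z).
\]
Multiply the identity $b_3(v,w,x)=b_3(x,w,v)$ by $xvz(y+z)$. It then says that these terms add up to
\begin{equation}\label{eq:remainder}
xz(y+z)\big(b(y,y+z)-b(-y,z)\big).
\end{equation}
Two cases of \eqref{eq:elementary} are
\begin{align*}
(y+z)\,b(y,y+z)&=(y+z)\,b(z,y+z)+p(z)-p(y),\\
z\,b(-y,z)&=z\,b(y+z,z)+p(y+z)-p(y).
\end{align*}
Substituting them shows that \eqref{eq:remainder} equals $x\Delta$.
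\end{proof}

\subsection{The isomorphism}

We use Lazard's lemma \cite{Laz}. For any abelian group $Q$, a symmetric homogeneous polynomial in $Q[x,y]$ of degree $n+1\geq2$ that satisfies \eqref{eq:cocycle} has the form
\[
\kappa\cdot\frac{(x+y)^{n+1}-x^{n+1}-y^{n+1}}{\epsilon_n}\qquad\text{with }\kappa\in Q.
\]

\begin{thm}\label{thm:main}
There is a ring isomorphism $\Omega_*\cong MU_{2*}$ that preserves Chern numbers. More generally, \eqref{eq:comparison} is an isomorphism for every $k$.
\end{thm}

\begin{proof}
Apply Lazard's lemma to $F$, and lift $\kappa$ to a class $\kappa_n\in\Omega_n$. Modulo $\kappa$ we have $(x+y)\,b(x,x+y)=p(y)$. Setting $x=-y$ gives $p=0$, and then $b=0$. So $\kappa$ generates $Q$, by Lemma \ref{lem:coefficients}. By induction on the degree, the classes $\kappa_1,\kappa_2,\dots$ generate the ring $\Omega_*$.

The number $s_n$ defines a homomorphism $Q\to\Z$. We evaluate it on $p$ and $b$ by \eqref{eq:fibre}, which is a sum over the torus-fixed points of the fibre. For $b$, the two fibres are $\PP^2$ and its blowup at a fixed point, and the contributions of their two common fixed points cancel. This gives
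\begin{align*}
s_n(p(y))&=y^{n-1}+(-y)^{n-1},\\
s_n(b(u,v))&=\frac{u^n+(v-u)^n}{u(v-u)}+\frac{v^n+(u-v)^n}{v(u-v)}-\frac{u^n+v^n}{uv}.
\end{align*}
Substituting, $s_n(F)=x^{n+1}+y^{n+1}-(x+y)^{n+1}$. Hence $s_n(\kappa_n)=-\epsilon_n$, and the images of the $\kappa_n$ are polynomial generators of $MU_*$. A ring homomorphism that sends a generating set to free polynomial generators is an isomorphism.

For general $k$, the $\beta_\alpha$ generate $\Omega_*(k)$ over $\Omega_*$ by Proposition \ref{prop:generation}, and their images form a basis over $MU_*$.
\end{proof}

\section{Universal Noether's Formula}\label{sec:noether}

An \textbf{additive invariant} of compact tropical $n$-manifolds is an isomorphism invariant, with values in an abelian group, that is additive on disjoint unions and respects \eqref{eq:M} and \eqref{eq:D}.

\begin{thm}[Universal Noether's Formula]\label{thm:universal}
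The additive invariants with values in an abelian group $A$ are exactly the homomorphisms $MU_{2n}\to A$, evaluated on the class with the same Chern numbers. In particular, an additive invariant is determined by its values on toric manifolds. For $n=2$, every additive invariant $\phi$ satisfies
\[
\phi(X)=\frac{c_1^2+c_2}{12}\,\phi(\PP^1\times\PP^1)+\frac{c_1^2-2c_2}{3}\,\big(\phi(\PP^2)-\phi(\PP^1\times\PP^1)\big),
\]
and both coefficients are integers.
\end{thm}

\begin{proof}
An additive invariant is a homomorphism $\Omega_n\to A$. So the first two statements follow from Theorem \ref{thm:main} and Proposition \ref{prop:generation}. The group $MU_4$ has basis $[\PP^1\times\PP^1]$ and $[\PP^2]-[\PP^1\times\PP^1]$. These classes have $(c_1^2,c_2)=(8,4)$ and $(1,-1)$, so the two coefficients are the coordinates in this basis.
\end{proof}

We apply the theorem to tropical homology \cite{IKMZ}. Put
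\[
\chi_y(X)=\sum_{p,q}(-1)^q\dim H_{p,q}(X;\R)\,y^p.
\]
Its value at $y=0$ is the topological Euler characteristic $\chi(X)$.

\begin{lemma}\label{lem:additive}
The invariant $\chi_y$ is additive.
\end{lemma}

\begin{proof}
For a matroidal fan $B$, let $h_B=\sum_p\dim\mathbf F_p(B)\,y^p$, where $\mathbf F_p$ is the $p$-th multi-tangent space. For a point $x$ with centred chart $\T^r\times B$, put $h(x)=h_B$. Then $\chi_y(X)=\int_Xh\,d\chi$, where an open cell of dimension $j$ has measure $(-1)^j$. The polynomial $h_{B(M)}$ has the same coefficients, up to sign and order, as the reduced characteristic polynomial of $M$ \cite[Proposition 3.11]{LRS}. Hence $h_{B\times\R}=(1+y)h_B$, and deletion--contraction gives $h_{B(M)}=h_{B(M\setminus e)}+y\,h_{B(M/e)}$.

A modification is a local isomorphism near each fibre that is a point. Every other fibre is a closed half-line. If $B(M)$ is the star at its top, the integral of $h$ over this fibre is
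\[
h_{B(M)}-(1+y)h_{B(M/e)}+h_{B(M/e)}=h_{B(M\setminus e)}.
\]
This proves \eqref{eq:M}.

For \eqref{eq:D}, note that everything is semialgebraic in the exponentials of the chart coordinates. We may therefore use the specialisation formula for Euler integrals along a proper map; see \cite{MP}. For $s$ close to $s_0$, it says that $\int_{X_s}f\,d\chi$ is the Euler integral, over $x\in\theta^{-1}(s_0)$, of the integral of $f$ over the part of $X_s$ in a small closed box around $x$.

For finite $s_0$ this shows that $\chi_y(X_s)$ is locally constant in $s$. Let $s_0=-\infty$, and suppose that exactly $j$ of the $D_i$ contain $x$. The part of $X_s$ in the box is a closed $(j-1)$-simplex times a closed conical neighbourhood in the remaining coordinates. So $x$ contributes $(1+y)^{j-1}h(x)$. The fibre of $P_I$ over $x\in D_I$ contributes $\chi_y(\PP^{|I|-1})h(x)$. The relation now follows from
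\[
\sum_{i=1}^j(-1)^{i-1}\binom ji\frac{1-(-y)^i}{1+y}=(1+y)^{j-1}.\qedhere
\]
\end{proof}

\begin{cor}\label{cor:todd}
Let $X$ be a compact tropical manifold of dimension $n$, with formal Chern roots $x_1,\dots,x_n$. Then
\[
\chi_y(X)=\int_X\prod_{i=1}^n\frac{x_i(1+ye^{-x_i})}{1-e^{-x_i}},\qquad\text{and in particular}\qquad\chi(X)=\deg\Todd_n(X).
\]
Every additive invariant that depends only on the homeomorphism type of $X$ is $\chi(X)$ times a fixed element of its group of values.
\end{cor}

\begin{proof}
Both sides of the first formula are additive. On a toric manifold $\T\Sigma$ both equal $\sum_{\sigma\in\Sigma}(-1-y)^{n-\dim\sigma}$. On the left this is the integral of $h$ over the orbits. On the right it follows from Example \ref{ex:toric} and the Hirzebruch--Riemann--Roch theorem for the complex toric variety. Now apply Theorem \ref{thm:universal}. For the last statement, every toric manifold of dimension $n$ is homeomorphic to a closed ball, so the invariant is constant on toric manifolds.
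\end{proof}

The next corollary is immediate from Theorem \ref{thm:main}.

\begin{cor}\label{cor:congruences}
The characteristic numbers of compact tropical $n$-manifolds with $k$ line bundles span the same lattice as those of closed stably complex $2n$-manifolds with $k$ line bundles. In particular, $\int_Xe^{c_1(L)}\Todd(X)$ is an integer for every line bundle $L$.
\end{cor}

\begin{exa}
The divisibility of $c_1^2+c_2$ by $12$ is thus the first of a complete list of congruences. For a compact tropical fourfold, the integrality of the Todd number is accompanied by the classical congruences $2c_1^4+c_1^2c_2\equiv0\pmod{12}$ and $c_1c_3\equiv2c_4\pmod4$.
\end{exa}

\section{Degenerations with few branches}\label{sec:sharp}

Only Proposition \ref{prop:degeneration} used degenerations with more than two components. In this section we show that they cannot be avoided.

\begin{thm}\label{thm:sharp}
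For every $m\geq2$ there is, in some dimension, an integer-valued invariant that respects disjoint unions, \eqref{eq:M}, and \eqref{eq:D} for all degenerations with at most $m$ of the $D_i$ through each point, but is non-zero on a manifold whose Chern numbers all vanish.
\end{thm}

The manifold will be integral affine. It is a higher rank version of the affine structures on hyperbolic torus bundles found by Fried and Goldman \cite{FG}.

Let $G$ be a non-abelian simple alternating group whose non-trivial irreducible complex representations all have dimension at least $m$. Hiller and Sah \cite{HS} showed that a finite group is the holonomy group of a closed flat manifold with $b_1=0$ if no non-trivial cyclic Sylow subgroup has a normal complement. So there is a torsion-free crystallographic group $\Pi$, acting on some $\R^k$ with translation subgroup $\Z^k$, such that $\Pi/\Z^k=G$ fixes no non-zero vector.

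The matrix $A=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ preserves the form $q_1=w_1^2-w_1w_2-w_2^2$. Let $z\in\Z^k$ act on $(\Z^2)^k$ by $(A^{z_1},\dots,A^{z_k})$. Let $\Lambda$ be the induced $\Pi$-module, and put $W=\Lambda\otimes\R$. Summing the translates of the map $(q_1,\dots,q_1)$ over the cosets of $\Z^k$ gives a $\Pi$-equivariant quadratic map $q\colon W\to\R^k$. It is integral on $\Lambda$, and its values span $\R^k$. Write $\langle w,w'\rangle=q(w+w')-q(w)-q(w')$. We need two properties.
\begin{enumerate}
\item[(i)] Some $z_0\in\Z^k$ acts on $W$ with no eigenvalue of modulus $1$.
\item[(ii)] The $\Pi$-modules $\R^k$ and $W$ are semisimple, and their complex irreducible constituents have dimension at least $m$.
\end{enumerate}
For $W$, both follow from the fact that $\Z^k$ acts diagonalisably, with non-trivial positive real characters. The characters of a constituent contain a $G$-orbit, and the logarithms of such an orbit span a representation of dimension at least $m$.

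Let $\Gamma=\Lambda\rtimes\Pi$ act on the points $(\xi,w)\in\R^k\times W$, with $\Pi$ acting diagonally and $\Lambda$ translating $w$. The action is free, proper and cocompact. In the coordinates $x=\xi+q(w)$ and $w$ it is integer affine, and $\lambda\in\Lambda$ has linear part $(x,w)\mapsto(x+\langle\lambda,w\rangle,w)$. The quotient is a closed integral affine manifold, so its Chern numbers vanish. Let $\mathcal S$ be the class of all integral affine manifolds that are diffeomorphic to it by a map identifying the linear holonomy representations. Put $\Gamma_1=\Lambda\rtimes\Z^k$.

\begin{lemma}\label{lem:normalform}
Every $X\in\mathcal S$ is a quotient $(\R^k\times W)/\Gamma$ for which there are invertible equivariant endomorphisms $\alpha$ of $\R^k$ and $\beta$ of $W$ with the following property. In the coordinates $\xi=x-q'(w)$ and $w$, where $q'(w)=\frac12\langle\beta^{-1}w,w\rangle$, the group $\Gamma_1$ acts by
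\[
z(\xi,w)=(\xi+\alpha z,zw),\qquad\lambda(\xi,w)=(\xi,w+\beta\lambda).
\]
The values of $q'$ span $\R^k$, and $X$ has volume $|\det\alpha\det\beta|/|G|$.
\end{lemma}

\begin{proof}
By a theorem of Goldman and Hirsch \cite{GH}, a closed affine manifold with a parallel volume form and the homotopy type of a solvmanifold is complete. This applies to the finite cover of $X$ with group $\Gamma_1$, which is a lattice in $W\rtimes\R^k$. So $X$ is the quotient by a free and proper affine action of $\Gamma$ with the given linear parts.

The action descends to $W$. There $z_0$ has a unique fixed point. It is the unique fixed point of $\Z^k$, so it is fixed by $\Pi$, and we take it as the origin. Then
\[
z(x,w)=(x+\alpha z,zw),\qquad\lambda(x,w)=(x+\langle\lambda,w\rangle+c(\lambda),w+\beta\lambda)
\]
with $\alpha$ and $\beta$ linear and equivariant. Properness makes $\alpha$ invertible. If $\beta$ were not surjective, $\Gamma$ would act freely and properly on the smaller space $\R^k\times\beta W$, contrary to its cohomological dimension.

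The group law gives $c(\lambda+\mu)=c(\lambda)+c(\mu)+\langle\lambda,\beta\mu\rangle$ and $c(z\lambda)=c(\lambda)$. So $\langle\lambda,\beta\mu\rangle$ is symmetric, and $c(\lambda)-\frac12\langle\lambda,\beta\lambda\rangle$ is linear and $z_0$-invariant, hence zero. The formulas for the action and for the volume follow. The polarisation of $q'$ is $\langle\beta^{-1}w,w'\rangle$, and its values span $\R^k$.
\end{proof}

\begin{lemma}\label{lem:nodivisor}
No $X\in\mathcal S$ contains a non-empty effective tropical divisor.
\end{lemma}

\begin{proof}
Such a divisor lifts to the corner locus of a convex function $\varphi$ on $\R^k\times W$, and $\varphi\circ\gamma-\varphi$ is affine for every $\gamma\in\Gamma_1$. We show that $\varphi$ is affine. We use the following fact twice. A convex function that changes by affine functions under a lattice of translations is a quadratic polynomial plus a periodic function. Its quadratic part is positive semidefinite, and if that part is zero then the function is affine.

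The slope of $\varphi\circ\gamma-\varphi$ along $\R^k$ is a homomorphism on $\Gamma_1$. It vanishes on $\Lambda$, because $(z_0-1)\Lambda$ consists of commutators and has finite index. So for $\lambda\in\Lambda$, the function $\varphi\circ\lambda-\varphi$ depends only on $w$. For $w\in\beta\Lambda$ and $j\in\Z$, it follows that $\varphi$ is $O(j^2)$ at the points $(j^2q'(w),\pm jw)$ of the orbit of the origin. By convexity, $\varphi(j^2q'(w),0)\leq O(j^2)$.

The quadratic part of $\varphi(\cdot,0)$ therefore vanishes on all these vectors $q'(w)$. They span $\R^k$, so $\varphi(\cdot,0)$ is affine. By convexity again, $\varphi$ is a linear function of $x$ plus a convex function of $w$. The quadratic part of the latter is positive semidefinite and $z_0$-invariant, so it is zero by (i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Let $\phi(X)$ be the number of connected components of $X$ that belong to $\mathcal S$. We check the relations on one connected component at a time. If a modification is not an isomorphism, then its source has boundary and its target contains an effective divisor. So $\phi$ respects \eqref{eq:M}, by Lemma \ref{lem:nodivisor}.

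Consider a connected degeneration with at most $m$ branches through each point. Over finite values $\theta$ is locally a projection, so if one $X_s$ lies in $\mathcal S$, all of them do. If no two of the $D_i$ meet, then $X_s\cong\theta^{-1}(-\infty)$ for $s\ll0$, and \eqref{eq:D} holds for $\phi$. Otherwise every component of every $P_I$ has boundary, and we must show that $X_s\notin\mathcal S$.

Let $j$ be the largest number of branches through a point, so that $2\leq j\leq m$. In a chart with $i$ branches, $X_s$ is the product of a bounded set and an $(i-1)$-simplex of size $|s|+O(1)$. Hence the volume of $X_s$ grows like $|s|^{j-1}$.

Suppose that $X_s\in\mathcal S$. The holonomy of the affine manifold $\theta^{-1}(\R)$ preserves $\theta$, so the endomorphisms $\alpha$ and $\beta$ of Lemma \ref{lem:normalform} are affine functions of $s$. By (ii) and Schur's lemma, $\det\alpha\det\beta$ is a product of polynomials in $s$, each raised to a power at least $m$. Its degree is therefore $0$ or at least $m$. This contradicts $1\leq j-1\leq m-1$.
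\end{proof}

These examples have large dimension and carry no effective divisors. We have not been able to decide the following.

\begin{question}
Do modifications and degenerations with at most two components give all the relations in $\Omega_2$? Do they suffice, in every dimension, to reduce a tropical submanifold of a projective toric manifold to a combination of toric manifolds?
\end{question}

\end{document}
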